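\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{df}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand\mb{\mathbb}
\newcommand\mc{\mathcal}
\newcommand\CC{\mb{C}}
\newcommand\OO{\mc{O}}
\newcommand\Oh{\widehat{\mc{O}}}
\newcommand\R{\mc{R}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\End{\mathrm{End}}
\newcommand\db{\bar\partial}
\newcommand\Dfhat{\widehat{\mathrm{Diff}}(\mb{C}^r,0)}

\title{Formal foliations around compact K\"ahler submanifolds with numerically flat normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textbf{Abstract:}
We prove that a compact K\"ahler submanifold with numerically flat normal bundle is a leaf of a canonical formal foliation, whatever its dimension and codimension.
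In particular, a compact K\"ahler hypersurface is a formal leaf if and only if the real Chern class of its normal bundle vanishes; this was known for curves in surfaces.
After constructing the foliation, we classify the holonomies that arise and extend the construction to normal crossing divisors with multiplicities.
We end by showing that for curves the hypothesis on the normal bundle is optimal.
\end{quote}

\section{Introduction}

\subsection{General setting}

Let $Y$ be a compact connected submanifold of a complex manifold $X$, which need not be compact.
We consider the following existence problem: does the formal neighborhood of $Y$ carry a regular foliation of which $Y$ is a leaf?

There is a classical necessary condition.
The linear part of the holonomy, or equivalently Bott's connection \cite{bott}, makes the normal bundle $N$ of a leaf into a flat bundle.

When $Y$ is a curve and $X$ a surface, this condition reads $Y\cdot Y=0$.
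Ueda \cite{ueda} described the successive obstructions to the existence of a foliation with unitary linear holonomy.
They do not vanish in general, but Claudon, Loray, Pereira and Touzet proved that a formal foliation always exists if nonlinear holonomy is allowed \cite[Theorem A]{clpt}.
Foliations normalized by conditions on their holonomy were then used to classify neighborhoods, by Loray, Thom and Touzet for elliptic curves \cite{ltt} and by Thom for curves of higher genus with trivial normal bundle \cite{thom}.

In higher dimension or codimension, the results we know of require an additional hypothesis on the embedding.
Theorem B of \cite{clpt} gives a foliation for some hypersurfaces, including those with trivial normal bundle, when $X$ itself is compact K\"ahler.
Koike \cite{koike_codim} and Gong and Stolovitch \cite{gs} obtain holomorphic foliations with linear holonomy in any codimension, under small divisor conditions, when all the formal obstructions vanish.
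The linearization theorems for singular curves \cite{koike_nodes,koike_sing} also assume that the formal obstructions vanish.

The difficulty in the general case is that the holonomy is built jet by jet, and the extension of a representation of $\pi_1(Y)$ to the next group of jets is obstructed.
For curves one can use special features of surface groups: Poincar\'e duality in \cite{clpt}, a free quotient in \cite{thom}.
Neither is available for an arbitrary K\"ahler group.

Our purpose is to solve the existence problem for all compact K\"ahler $Y$ with numerically flat normal bundle, with no other assumption on the embedding.

\subsection{Notations}

We allow $Y$ to be singular, so let $Y$ be a compact connected reduced complex space.
It is \emph{of class $\mc{C}$} if it is the holomorphic image of a compact K\"ahler manifold, possibly disconnected.
It is \emph{weakly normal} if every continuous function with analytic graph on an open subset of $Y$ is holomorphic.
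Normal spaces and spaces with normal crossings are weakly normal.

A \emph{formal neighborhood of codimension $r$} of $Y$ is a sheaf of commutative $\CC$-algebras $\Oh$ on $Y$ with an ideal $I$ such that $\Oh/I=\OO_Y$, the sheaf $N^*=I/I^2$ is locally free of rank $r$, the maps $\Sym^kN^*\to I^k/I^{k+1}$ are isomorphisms, and
\[
\Oh=\varprojlim \OO_k,\qquad\text{where }\OO_k=\Oh/I^{k+1}.
\]
The main example is the completion of a complex manifold along a submanifold, or along a reduced local complete intersection.
A \emph{system of local equations} is an $r$-tuple of local sections of $I$ which induces a frame of $N^*$.

Write $\Dfhat$ for the group of formal diffeomorphisms of $(\CC^r,0)$.
A \emph{formal foliation having $Y$ as a leaf} is given by systems of local equations $y_i$ on the open sets $U_i$ of a covering of $Y$, such that
\[
y_j=\varphi_{ji}(y_i)
\]
for locally constant maps $\varphi_{ji}:U_i\cap U_j\to\Dfhat$.
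For a submanifold of a manifold the $y_i$ are formal submersions, so the foliation is regular.
The cocycle $(\varphi_{ji})$ defines the holonomy $\pi_1(Y)\to\Dfhat$ up to conjugacy.

The polynomials in $y_i$ with constant coefficients form a local system $\R_k\subset\OO_k$, the sheaf of \emph{$k$-jets of first integrals}.
Two collections $(y_i)$ define the same foliation when they have the same sheaves $\R_k$.

Local systems are complex and of finite rank.
If $\mb{V}$ is a local system, $V=\mb{V}\otimes\OO$ denotes the associated holomorphic bundle.
A holomorphic bundle on a compact K\"ahler manifold is \emph{numerically flat} if it is a successive extension of unitary flat bundles.
By \cite[Theorem 1.18]{dps}, this is the same as being nef with vanishing real first Chern class.
On a singular $Y$, a bundle is called numerically flat if its pull-back by every holomorphic map from a compact K\"ahler manifold is so.

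\subsection{Results}

A numerically flat bundle may have many flat structures, but Simpson showed that one of them is distinguished \cite[Section 3]{simpson}.
Its connection is the sum of a unitary flat connection and a nilpotent antiholomorphic $1$-form.
We call these local systems \emph{canonical} (definitions \ref{df_smooth} and \ref{df_singular}), and we call a formal foliation canonical if all its sheaves $\R_k$ are.
Section \ref{sec_flat} recalls Simpson's result with a proof and extends it to weakly normal spaces.
The main theorem is proved in section \ref{sec_foliation}.

\begin{thm}
\label{thm_main}
Let $Y$ be a compact connected K\"ahler manifold or, more generally, a compact connected weakly normal space of class $\mc{C}$.
Every formal neighborhood of $Y$ with numerically flat normal bundle carries exactly one canonical formal foliation having $Y$ as a leaf.

A morphism between two such neighborhoods, possibly of different spaces, pulls back first integrals of the canonical foliation to first integrals of the canonical foliation.
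\end{thm}

In several situations the existence problem thus has a purely topological answer.

\begin{cor}
\label{cor_chern}
Let $Y$ be a compact connected K\"ahler submanifold of a complex manifold, with normal bundle $N$.
\begin{enumerate}
\item If $Y$ is a hypersurface, or if $N$ is nef, then $Y$ is a leaf of a regular formal foliation if and only if $c_1(N)=0$ in $H^2(Y,\mb{R})$.
\item If $Y$ is projective and $N$ is slope semistable for some polarization, then $Y$ is a leaf of a regular formal foliation if and only if $c_1(N)$ and $c_2(N)$ vanish in real cohomology.
\end{enumerate}
\end{cor}

Since the foliation involves no choice, its holonomy is a formal invariant of the neighborhood.
Section \ref{sec_holonomy} describes this invariant when $Y$ is smooth and $N$ is unitary flat.
Put $V_k=\Sym^kN^*\otimes N$.
This is the bundle of homogeneous vector fields of degree $k$ on the fibers of $N$, so there are brackets $V_i\otimes V_j\to V_{i+j-1}$.
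Let $G_N$ be the group of formal diffeomorphisms of a fiber $(N_p,0)$ which commute with the unitary monodromy.

\begin{thm}
\label{thm_holonomy}
Let $Y$ be a compact connected K\"ahler manifold and $N$ a unitary flat bundle on $Y$.
The conjugacy classes of holonomies of canonical foliations, on formal neighborhoods with normal bundle $N$, are in bijection with
\[
\Big\{\theta=(\theta_k)\in\prod_{k\geq 2}H^1(Y,V_k)\ :\ [\theta,\theta]=0\text{ in }\prod_{k\geq2}H^2(Y,V_k)\Big\}\Big/G_N.
\]
A neighborhood has local equations with $y_j=T_{ji}y_i$ modulo $I^{k+1}$, for locally constant unitary matrices $T_{ji}$, if and only if $\theta_2=\dots=\theta_k=0$.
\end{thm}

The Ueda type is therefore the smallest $k$ with $\theta_{k+1}\neq0$.
Ueda's sequence of obstructions stops at this order, whereas $\theta$ is defined to all orders.

Theorem \ref{thm_main} applies to reduced normal crossing divisors.
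In section \ref{sec_divisors} we allow multiplicities.

\begin{thm}
\label{thm_divisor}
Let $D=\sum m_iD_i$ be an effective divisor with simple normal crossings and compact connected support in a complex manifold.
Suppose that each $D_i$ is projective and that $c_1(\OO(D)|_{D_i})=0$ in $H^2(D_i,\mb{R})$.
Then the formal completion along $D$ is covered by open sets carrying formal equations $f_\alpha$ of $D$, multiplicities included, such that
\[
df_\alpha\wedge df_\beta=0
\]
on the overlaps.
\end{thm}

After blow-ups, this covers every compact connected effective divisor on a smooth surface which is orthogonal to its components, whatever its singularities.

Lastly, one may ask whether flatness of $N$ is enough in theorem \ref{thm_main}.
We show in section \ref{sec_sharp} that it is not, and that for curves our hypothesis is the exact one.

\begin{thm}
\label{thm_sharp}
For a holomorphic vector bundle $N$ on a compact Riemann surface $C$, the following are equivalent:
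\begin{enumerate}
\item $C$ is a leaf of a formal foliation in every formal neighborhood with normal bundle $N$;
\item $C$ is a leaf of a formal foliation in every analytic neighborhood with normal bundle $N$;
\item $N$ is semistable of degree $0$.
\end{enumerate}
\end{thm}

\section{Construction of flat structures}
\label{sec_flat}

\subsection{K\"ahler manifolds}

The content of this subsection is due to Simpson \cite[Section 3]{simpson}.
We give the proofs because the explicit form of the connections is needed later.

Let $Z$ be a compact K\"ahler manifold and $E$ a bundle with a unitary flat connection $d_E=\partial+\db$.
Denote by $\mc{H}^q(E)$ the space of $E$-valued $(0,q)$-forms $\alpha$ which are antiholomorphic, that is, $\partial\alpha=0$.
We have $\partial^*\alpha=0$ for reasons of type, and the Laplacians of $\partial$ and $\db$ are equal.
Hence $\mc{H}^q(E)$ is the space of harmonic $(0,q)$-forms: its elements are $d_E$-closed and
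\begin{equation}
\label{eq_hodge}
\mc{H}^q(E)\simeq H^q(Z,E).
\end{equation}
Products and holomorphic pull-backs of antiholomorphic forms are antiholomorphic.

\begin{df}
\label{df_smooth}
A \emph{model} on $Z$ is a pair $(E,\theta)$, where $E$ is unitary flat, $\theta\in\mc{H}^1(\End E)$ satisfies $\theta\wedge\theta=0$, and $\theta$ is strictly triangular for some filtration of $E$ by flat subbundles.
The connection $d_E+\theta$ is then flat.
A local system on $Z$ is \emph{canonical} if it is isomorphic to the sheaf of parallel sections of such a connection.
\end{df}

Models are stable under direct sums, tensor products, duals and pull-backs.
The holomorphic bundle attached to a model is $(E,\db+\theta)$, and it is numerically flat.

\begin{lem}
\label{lem_complex}
For every model, the inclusion
\[
(\mc{H}^\bullet(E),\,\theta\wedge\cdot)\longrightarrow(A^{0,\bullet}(E),\,\db+\theta)
\]
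into the Dolbeault complex is a quasi-isomorphism.
In particular, a global holomorphic section $s$ of $(E,\db+\theta)$ satisfies $d_Es=0$ and $\theta s=0$.
\end{lem}

\begin{proof}
The filtration of $E$ induces finite filtrations of both complexes.
It splits orthogonally as a filtration of unitary flat bundles, and $\theta$ acts by zero on the graded pieces.
On these pieces the statement is \eqref{eq_hodge}.
\end{proof}

\begin{lem}
\label{lem_simpson}
Every numerically flat bundle $V$ on $Z$ contains a unique canonical local system $V^c$ with $V^c\otimes\OO_Z=V$.
Its formation commutes with pull-backs, and every holomorphic morphism $V\to W$ between numerically flat bundles sends $V^c$ into $W^c$.
Local subsystems and quotients of canonical local systems are canonical.
\end{lem}

\begin{proof}
Let $(E',\theta')$ and $(E'',\theta'')$ be models with holomorphic bundles $V'$ and $V''$, and apply lemma \ref{lem_complex} to $\Hom(E'',E')$.
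In degree $0$, it says that holomorphic morphisms $V''\to V'$ are parallel.
This proves the assertion on morphisms.
Applied to the identity it gives uniqueness, and compatibility with pull-backs follows.

In degree $1$, it says that an extension of $V''$ by $V'$ is represented by a form $\beta\in\mc{H}^1(\Hom(E'',E'))$ with $\theta'\wedge\beta+\beta\wedge\theta''=0$.
The extension then comes from the model
\[
\left(E'\oplus E'',\begin{pmatrix}\theta'&\beta\\0&\theta''\end{pmatrix}\right).
\]
Existence follows by induction on the rank.

Finally, let $\mb{K}$ be a local subsystem of a canonical $\mb{V}$, and put $\mb{W}=\mb{V}/\mb{K}$.
The composition factors of $\mb{V}$ are unitary, so $K$ and $W$ are numerically flat.
The morphisms $K\to V\to W$ give $K^c\subset K\cap\mb{V}=\mb{K}$ and $\mb{W}\subset W^c$.
Both inclusions are equalities because the ranks agree.
\end{proof}

\subsection{Weakly normal spaces}

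Let now $Y$ be as in theorem \ref{thm_main}.

\begin{df}
\label{df_singular}
A local system on $Y$ is \emph{canonical} if its pull-back by every holomorphic map from a compact K\"ahler manifold is canonical.
\end{df}

For a K\"ahler manifold this agrees with definition \ref{df_smooth}.
The next statement collects what the construction of foliations requires.

\begin{prop}
\label{prop_class}
Canonical local systems on $Y$ have the following properties.
\begin{enumerate}
\item[(a)] They include the constant sheaf $\CC$, and they are stable under direct sums, tensor products, local subsystems and quotients.
\item[(b)] If $\mb{V}$ and $\mb{W}$ are canonical, every $\CC$-linear morphism of sheaves $\mb{V}\to W$ takes its values in $\mb{W}$.
\item[(c)] Every numerically flat bundle is of the form $\mb{V}\otimes\OO_Y$ with $\mb{V}$ canonical.
\item[(d)] If $\mb{V}$ and $\mb{W}$ are canonical, every class in $H^1(Y,\Hom(V,W))$ is the image of a class in $H^1(Y,\Hom(\mb{V},\mb{W}))$ for which the associated extension of $\mb{V}$ by $\mb{W}$ is canonical.
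\end{enumerate}
\end{prop}

The proof is a descent argument and uses two standard facts.
First, a reduced complex space with a finite map to a compact K\"ahler manifold has a K\"ahler resolution, since Hironaka's resolutions are projective.
Second:
\begin{itemize}
\item[$(*)$] if $T'\to T$ is a surjective map of second countable complex spaces, a continuous function on $T$ whose pull-back is locally constant is itself locally constant.
\end{itemize}
Indeed, such a function takes countably many values and $T$ is locally connected.

\begin{proof}
Fix a surjective map $f:Z\to Y$ from a compact K\"ahler manifold.
Property (a) follows from the smooth case.
For (b), write the morphism as a holomorphic matrix in local frames of $\mb{V}$ and $\mb{W}$.
Its pull-back to $Z$ is locally constant by lemma \ref{lem_simpson}, so the matrix is locally constant by $(*)$.

Let us prove (c).
Let $V$ be numerically flat, and let $\mb{V}\subset V$ be the sheaf of sections $s$ such that $f^*s$ lies in $(f^*V)^c$.
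We claim that every vector $v$ in the fiber of $V$ at a point $p$ is the value of a local section of $\mb{V}$.

The vector $v$ defines a section of $f^*V$ over the reduced fiber $F=f^{-1}(p)$.
On a K\"ahler resolution of $F$, the pull-back of $V$ is trivial and its canonical local system consists of the constant sections.
By compatibility with pull-backs and $(*)$, the coordinates of $v$ in local frames of $(f^*V)^c$ are locally constant on $F$.
So $v$ is a section of the restriction of the local system $(f^*V)^c$ to $F$, and it extends to a neighborhood of $F$.
Since $f$ is proper, we get a section $\sigma$ of $(f^*V)^c$ over $f^{-1}(U)$ for some neighborhood $U$ of $p$.

Let $Z_1$ be a K\"ahler resolution of the reduced space $Z\times_YZ$, with projections $q_1,q_2$ to $Z$, and put $h=fq_1=fq_2$.
The difference $q_1^*\sigma-q_2^*\sigma$ is a section of the local system $(h^*V)^c$ over $h^{-1}(U)$.
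It vanishes at the points of $h^{-1}(p)$, hence near them.
After shrinking $U$, it vanishes identically.
This means that $\sigma$ is constant on the fibers of $f$.
As $f$ is proper and surjective, $\sigma=f^*s$ for a continuous section $s$ of $V$ over $U$.
The graph of $s$ is analytic by Remmert's proper mapping theorem, so $s$ is holomorphic by weak normality.
The claim is proved.

It follows that $V$ has local frames made of sections of $\mb{V}$.
They pull back to frames of $(f^*V)^c$, so by $(*)$ every section of $\mb{V}$ has locally constant coordinates in them.
Thus $\mb{V}$ is a local system, $\mb{V}\otimes\OO_Y=V$ and $f^{-1}\mb{V}=(f^*V)^c$.

Let $g:Z'\to Y$ be another map from a compact K\"ahler manifold.
A K\"ahler resolution of the reduced space $Z\times_YZ'$ maps onto $Z'$.
The two local systems $g^{-1}\mb{V}$ and $(g^*V)^c$ contained in $g^*V$ have the same pull-back to this resolution, namely the canonical one.
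They are equal by $(*)$, applied to a matrix comparing their frames.
Hence $\mb{V}$ is canonical.

For (d), consider the extension of bundles $0\to W\to Q\to V\to0$ defined by the class.
The bundle $Q$ is numerically flat, so it comes from a canonical local system by (c).
By (b), the two maps come from morphisms of local systems.
These form an exact sequence, as one sees on the fibers, and its class is the one required.
\end{proof}

\section{Construction of the foliation}
\label{sec_foliation}

Fix a formal neighborhood of $Y$ with numerically flat normal bundle, and put $S_k=I^k/I^{k+1}=\Sym^kN^*$.
By proposition \ref{prop_class}, $N^*$ comes from a canonical local system $\mb{S}_1$, and $S_k$ comes from the canonical local system $\mb{S}_k=\Sym^k\mb{S}_1$.

As in \cite{clpt} and \cite{thom}, we proceed order by order and replace at each step a holomorphic cocycle by a constant one.
As in \cite{thom}, the constant cocycle is singled out by a condition on the holonomy.
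However, we do not try to extend a cocycle of jets of diffeomorphisms.
We construct $\R_k$ only as a sheaf of vector spaces, which is a linear problem, and a maximality property then shows that it is an algebra.

\begin{df}
A canonical local system $\R\subset\OO_k$ is \emph{maximal} if every $\CC$-linear morphism of sheaves $\mb{W}\to\OO_k$, with $\mb{W}$ canonical, takes its values in $\R$.
\end{df}

There is at most one maximal local system in $\OO_k$.
By property (b), $\R_0=\CC$ is maximal in $\OO_0=\OO_Y$.

\begin{lem}
\label{lem_step}
Let $k\geq1$ and suppose that $\OO_{k-1}$ contains a maximal local system $\R_{k-1}$.
Then $\OO_k$ contains a maximal local system $\R_k$, and reduction modulo $I^k$ gives an exact sequence
\begin{equation}
\label{eq_step}
0\to\mb{S}_k\to\R_k\to\R_{k-1}\to0.
\end{equation}
\end{lem}

\begin{proof}
On a sufficiently fine covering $(U_i)$, lift a basis of $\R_{k-1}$ to $\OO_k$.
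This gives $\CC$-linear lifts $\sigma_i:\R_{k-1}|_{U_i}\to\OO_k|_{U_i}$.
The differences $\sigma_j-\sigma_i$ form a cocycle with values in the sheaf
\[
\Hom_\CC(\R_{k-1},S_k)=\Hom_{\OO_Y}(\R_{k-1}\otimes\OO_Y,S_k).
\]
By property (d), after refining the covering we can write
\[
\sigma_j-\sigma_i=c_{ij}+b_j-b_i,
\]
where $b_i:\R_{k-1}|_{U_i}\to S_k|_{U_i}$, and where $(c_{ij})$ is a cocycle with values in $\Hom(\R_{k-1},\mb{S}_k)$ defining a canonical extension.
The new lifts $\tau_i=\sigma_i-b_i$ satisfy $\tau_j-\tau_i=c_{ij}$.
Therefore the subsheaves
\[
\mb{S}_k\oplus\tau_i(\R_{k-1})\subset\OO_k|_{U_i}
\]
glue to a local system $\R_k$.
It fits into \eqref{eq_step} and is isomorphic to the extension defined by $(c_{ij})$, so it is canonical.

To check maximality, let $u:\mb{W}\to\OO_k$ be $\CC$-linear with $\mb{W}$ canonical.
The reduction of $u$ takes its values in $\R_{k-1}$.
Form the fiber product
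\[
\mb{W}'=\mb{W}\times_{\R_{k-1}}\R_k\subset\mb{W}\oplus\R_k.
\]
It is canonical by (a), and it maps onto $\mb{W}$.
The morphism $(w,\rho)\mapsto u(w)-\rho$ sends $\mb{W}'$ into $S_k$, hence into $\mb{S}_k$ by (b).
Thus $u(\mb{W})\subset\R_k$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_main}]
Lemma \ref{lem_step} gives a maximal $\R_k\subset\OO_k$ for every $k$.
Apply maximality to the unit $\CC\to\OO_k$ and to the multiplication $\R_k\otimes_\CC\R_k\to\OO_k$, whose sources are canonical by (a).
We find that $\R_k$ is a subalgebra of $\OO_k$.

Cover $Y$ by connected and simply connected open sets $U_i$.
All the local systems $\R_k$ are constant on $U_i$.
By \eqref{eq_step}, a basis of $\mb{S}_1(U_i)$ lifts to an $r$-tuple
\[
y_i\in\varprojlim\R_k(U_i)^r\subset\Oh(U_i)^r,
\]
which is a system of local equations.
The monomials of degree $k$ in $y_i$ induce a basis of $\mb{S}_k$.
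By induction on $k$, the monomials of degree at most $k$ form a basis of $\R_k$ on $U_i$.
So on every connected open subset of $U_i$, the sections of $\varprojlim\R_k$ are exactly the formal power series in $y_i$.

In particular, on each component of $U_i\cap U_j$ we have $y_j=\varphi_{ji}(y_i)$, where $\varphi_{ji}$ is a formal map without constant term.
Its linear part is invertible because both systems induce frames of $N^*$.
The $y_i$ thus define a formal foliation, whose sheaves of jets of first integrals are the $\R_k$.

If another canonical foliation has sheaves $\R'_k$, then $\R'_k\subset\R_k$ by maximality.
Both have rank $\binom{r+k}{r}$, so they are equal.

Lastly, a morphism of neighborhoods consists of a holomorphic map $\phi:Y'\to Y$ and a morphism of algebras $\phi^{-1}\Oh\to\Oh'$ lifting $\phi^*$.
The local system $\phi^{-1}\R_k$ is canonical, so its image in $\OO'_k$ lies in the maximal one.
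\end{proof}

\begin{proof}[Proof of corollary \ref{cor_chern}]
The conditions are necessary because a flat bundle has vanishing real Chern classes.
Conversely, each of them implies that $N$ is numerically flat.
For a line bundle this follows from the $\partial\db$-lemma, and for a nef bundle it is \cite[Theorem 1.18]{dps}.
On a projective manifold, a semistable bundle with $c_1=c_2=0$ is a successive extension of stable bundles with vanishing Chern classes \cite[Theorem 2]{simpson}.
These are unitary flat by the theorem of Donaldson, Uhlenbeck and Yau.
\end{proof}

\section{Classification of canonical holonomies}
\label{sec_holonomy}

Here $Y$ is a compact K\"ahler manifold and $N$ is unitary flat.
Consider the bundles of algebras
\[
\mc{A}=\prod_{j\geq0}\Sym^jN^*,\qquad \mc{A}_k=\mc{A}\Big/\prod_{j>k}\Sym^jN^*,
\]
and write $d_0$ for all the unitary connections induced by that of $N$.
The bundle $\prod_{k\geq2}V_k$ acts on $\mc{A}$ by derivations, and $G_N$ is identified with the group of $d_0$-parallel automorphisms of $\mc{A}$.
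Thanks to \eqref{eq_hodge}, we identify $H^q(Y,V_k)$ with $\mc{H}^q(V_k)$; this is compatible with brackets.

The proof below is a gauge argument of the kind used by Goldman and Millson \cite{gm}.

\begin{proof}[Proof of theorem \ref{thm_holonomy}]
Start from a canonical foliation, and regard $\R_k$ as a smooth bundle of algebras with a flat connection.
Choose smooth linear lifts of $N^*$ to the maximal ideals of these algebras, compatible as $k$ varies.
They identify $\R_k$ with $\mc{A}_k$.
Since $\mb{S}_1$ is the unitary local system of $N^*$, the connection becomes
\[
d_0+\sum_{k\geq2}a_k,
\]
where $a_k$ is a smooth $1$-form with values in $V_k$.

We normalize the $a_k$ one after the other.
Suppose that $a_j=\theta_j\in\mc{H}^1(V_j)$ for $j<k$.
The part of type $(0,2)$ and degree $k$ of the flatness equation is
\[
\db a_k^{0,1}=-\frac12\sum_{i+j=k+1}[\theta_i,\theta_j].
\]
The right hand side is antiholomorphic, hence harmonic, and the left hand side is $\db$-exact.
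So both vanish, and $a_k^{0,1}=\theta_k+\db b$ with $\theta_k\in\mc{H}^1(V_k)$ and $b$ a smooth section of $V_k$.
The gauge transformation $\exp(-b)$ leaves the lower terms unchanged and replaces $a_k$ by $a_k-d_0b=\theta_k+\beta$, where $\beta$ has type $(1,0)$.

The brackets above vanish in all degrees up to $k$, so $(\mc{A}_k,\theta_2+\dots+\theta_k)$ is a model.
Its connection and that of $\R_k$ are both canonical and define the same holomorphic structure.
They coincide by lemma \ref{lem_simpson}.
As $V_k$ acts faithfully on $\mc{A}_k$, we get $\beta=0$.

Only finitely many of these gauge transformations act nontrivially on a given $\mc{A}_k$.
In the limit, the connection is $d_0+\theta$ with $\theta\in\prod\mc{H}^1(V_k)$ and $[\theta,\theta]=0$.

A conjugacy between two holonomies is an isomorphism of flat bundles of algebras $g:(\mc{A},d_0+\theta)\to(\mc{A},d_0+\theta')$.
Lemma \ref{lem_complex}, applied to each $\Hom(\mc{A}_k,\mc{A}_k)$, shows that $d_0g=0$ and $\theta'g=g\theta$.
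So the holonomies are conjugate exactly when $\theta$ and $\theta'$ are in the same orbit of $G_N$.

Conversely, let $\theta$ satisfy $[\theta,\theta]=0$ in cohomology.
By \eqref{eq_hodge} the equation holds for the antiholomorphic representatives, so $d_0+\theta$ is a flat connection on the bundle of algebras $\mc{A}$.
Its local trivializations give a locally constant cocycle $(\varphi_{ji})$ with values in $\Dfhat$.
Glue the sheaves $\OO_{U_i}[[y_i]]$ by $y_j=\varphi_{ji}(y_i)$.
The resulting neighborhood has normal bundle $N$, and the foliation $(y_i)$ is canonical with invariant $\theta$.

It remains to prove the last assertion.
If $\theta_2=\dots=\theta_k=0$, orthonormal parallel frames of $N^*\subset\mc{A}_k$ are local sections of $\R_k\subset\OO_k$, and they give the required equations.
Conversely, such equations span a unitary local system in $\OO_k$, which lies in $\R_k$ by maximality.
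Taking polynomials in them, we obtain an isomorphism $g:(\mc{A}_k,d_0)\to(\mc{A}_k,d_0+\theta)$.
By lemma \ref{lem_complex} we have $\theta g=0$, so $\theta$ acts by zero on $\mc{A}_k$.
\end{proof}

\section{Divisors with multiplicities}
\label{sec_divisors}

Let $D=\sum m_iD_i\subset X$ be as in theorem \ref{thm_divisor}.
The normal bundle of the reduced divisor need not be flat, and we correct this with an orbifold structure.

Let $m$ be the least common multiple of the $m_i$, and put $n_i=m/m_i$.
Let $q:\mc{X}\to X$ be the orbifold obtained by taking a root of order $n_i$ along each $D_i$.
Near a point where the components of $D$ have equations $z_j=0$, $j\in J$, it has a polydisc chart in which $z_j=w_j^{n_j}$, with group $\Gamma=\prod_{j\in J}\mu_{n_j}$.
The equations $\prod_{j\in J}w_j=0$ define a reduced normal crossing divisor $\mc{Y}\subset\mc{X}$, and
\begin{equation}
\label{eq_root}
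q^*D=m\mc{Y}.
\end{equation}
Denote by $s_j$ the canonical section of $\OO(D_j)$.
Lifting a map $g:Z\to X$ to $\mc{X}$ amounts to choosing line bundles $M_j$ on $Z$, sections $t_j$ of $M_j$, and isomorphisms $(M_j^{n_j},t_j^{n_j})\simeq g^*(\OO(D_j),s_j)$; see \cite{cadman}.

\begin{lem}
\label{lem_orbifold}
The normal bundle of $\mc{Y}$ is numerically flat, and there is a surjective map $Z\to\mc{Y}$ from a projective manifold, possibly disconnected.
\end{lem}

\begin{proof}
Let $g$ be a map from a connected compact K\"ahler manifold to $\mc{Y}$.
The image of $qg$ lies in a single $D_i$.
By \eqref{eq_root}, the $m$-th power of $g^*\OO(\mc{Y})$ is the pull-back of $\OO(D)|_{D_i}$.
So $g^*\OO(\mc{Y})$ has vanishing real Chern class and is unitary flat.

Fix $i$.
By the covering lemma of Bloch and Gieseker \cite[Theorem 4.1.10]{laz}, there is a finite surjective map from a projective variety to $D_i$ on which each $\OO(D_j)$ acquires a root $M_j$ of order $n_j$.
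Pass to the cyclic coverings extracting roots $t_j$ of the sections $s_j$ for $j\neq i$, keep an irreducible component mapping onto $D_i$, and resolve its singularities.
With $t_i=0$, we get a map from a projective manifold onto the part of $\mc{Y}$ above $D_i$.
Take the disjoint union over $i$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_divisor}]
We first check that the construction of the foliation applies to $\mc{Y}$.
Sheaves are now taken on the \'etale charts $U\to\mc{Y}$, and intersections of open sets are replaced by fiber products.
The charts have normal crossings, so they are weakly normal.

In the proof of proposition \ref{prop_class}, use the map $f:Z\to\mc{Y}$ of lemma \ref{lem_orbifold} and read $f^{-1}(U)$ as $Z\times_{\mc{Y}}U$.
This is a manifold, and it is proper and surjective over $U$.
The fiber $F$ and the products $Z\times_{\mc{Y}}Z$ and $Z\times_{\mc{Y}}Z'$ are ordinary complex spaces, finite over $Z$, $Z\times Z$ and $Z\times Z'$ respectively.
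They therefore have K\"ahler resolutions, and lemma \ref{lem_simpson} is only ever applied on manifolds.
The other steps of that proof are local on the charts, and lemma \ref{lem_step} only uses cocycles and properties (a)--(d).
We thus obtain sheaves of algebras $\R_k$ on $\mc{Y}$.

In a polydisc chart, $\mc{Y}$ is contractible.
So the sections of $\varprojlim\R_k$ there form a ring $\CC[[y]]$, where $y=u\prod_{j\in J}w_j$ for a formal unit $u$.
This ring is stable under $\Gamma$.
For $\gamma=(\gamma_j)\in\Gamma$, write $\gamma^*y=\chi(\gamma)y+O(y^2)$.
Dividing by $\prod w_j$ and evaluating at the origin gives $\chi(\gamma)=\prod\gamma_j$, hence $\chi^m=1$.
Replace $y$ by
\[
\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\chi(\gamma)^{-1}\gamma^*y,
\]
which is another generator of the same ring.
Then $\gamma^*y=\chi(\gamma)y$ exactly, and $u$ is $\Gamma$-invariant.
Consequently
\[
y^m=u^m\prod_{j\in J}z_j^{m_j}
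\]
descends to a formal equation $f_\alpha$ of $D$ on $X$.

Near a point of an overlap, $f_\alpha$ and $f_\beta$ pull back in a chart to power series in one and the same function.
So the pull-back of $df_\alpha\wedge df_\beta$ vanishes.
Pulling back formal differential forms to a chart is injective, which ends the proof.
\end{proof}

\section{Neighborhoods without foliations}
\label{sec_sharp}

Let $C$ be a compact Riemann surface of genus $g$ with canonical bundle $K$.
Let $N$ be a bundle on $C$, and keep the notation $V_k=\Sym^kN^*\otimes N$.
A holomorphic connection $\nabla$ on $N$ induces one on $V_k$, and hence a linear map
\[
\nabla_k:H^1(C,V_k)\to H^1(C,K\otimes V_k).
\]

Cover $C$ by the complement $U_0$ of a closed disc and a slightly larger open disc $U_1$.
Both are Stein, so any class in $H^1(C,V_k)$ is represented by a section $u$ of $V_k$ on the annulus $U_0\cap U_1$.
For $k\geq2$, glue neighborhoods of the zero sections of $N|_{U_0}$ and $N|_{U_1}$ by
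\[
(x,v)\mapsto(x,v+u_x(v)).
\]
We obtain an analytic neighborhood $X_u$ of $C$ with normal bundle $N$.

\begin{lem}
\label{lem_obstruction}
If $C$ is a leaf of a formal foliation on $X_u$, then $\nabla_k[u]=0$ for some holomorphic connection $\nabla$ on $N$.
\end{lem}

\begin{proof}
The foliation is transverse to the fibers of the projection $(x,v)\mapsto x$.
Over $U_i$, in a local frame of $N$, it is therefore given by a differential system
\[
dv=A^i_1v+\sum_{j\geq2}A^i_j(v).
\]
Here $d-A_1^i$ is a holomorphic connection on $N|_{U_i}$, and $A^i_j\in H^0(U_i,K\otimes V_j)$ for $j\geq2$.
Substitute $v+u(v)$ for $v$ in the system over $U_1$ and compare with the system over $U_0$.
The terms of degree $1$ give $A_1^0=A_1^1=:A_1$, so $\nabla=d-A_1$ is defined on all of $C$.
The terms of degree $k$ give
\[
A^1_k(v)-A^0_k(v)=(d_xu)(v)+\frac{\partial u}{\partial v}(v)\,A_1v-A_1u(v)=(\nabla u)(v).
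\]
Thus $\nabla u$ is a coboundary.
\end{proof}

\begin{lem}
\label{lem_rank}
Suppose that $N$ has degree $0$ and contains a subbundle $L$ of slope $\mu>0$.
Then $\nabla_k$ has rank at least $k\mu-g$, for every holomorphic connection $\nabla$ on $N$.
\end{lem}

\begin{proof}
By Serre duality and Stokes' formula, $\nabla_k$ is up to sign the transpose of
\[
\nabla:H^0(C,V_k^*)\to H^0(C,K\otimes V_k^*).
\]
Fix $p\in C$.
A parallel section vanishing at $p$ is zero, so this map is injective on $H^0(C,V_k^*(-p))$.
The bundle $V_k^*(-p)$ contains $\Sym^kL\otimes N^*(-p)$, whose slope is $k\mu-1$.
By the Riemann--Roch formula, the latter has at least $k\mu-g$ independent sections.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_sharp}]
A semistable bundle of degree $0$ is a successive extension of stable bundles of degree $0$, and these are unitary flat \cite{ns}.
So the third assertion implies the first by theorem \ref{thm_main}.
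The first clearly implies the second.

Assume the second assertion.
Applied to the total space of $N$, it shows that $N$ is flat, hence of degree $0$.
The holomorphic connections on $N$ form an affine space of dimension $e=h^0(C,K\otimes\End N)$.

Suppose that $N$ is not semistable.
By lemma \ref{lem_rank}, we can choose $k\geq2$ such that every $\nabla_k$ has rank at least $e+1$.
The set of pairs $(\nabla,[u])$ with $\nabla_k[u]=0$ is algebraic, and its dimension is at most
\[
e+\big(h^1(C,V_k)-e-1\big)<h^1(C,V_k).
\]
Hence some class $[u]$ is killed by no $\nabla_k$.
By lemma \ref{lem_obstruction}, the curve $C$ is not a leaf of any formal foliation on $X_u$, a contradiction.
\end{proof}

Flat bundles which are not semistable exist in every genus $g\geq2$: the nontrivial extension of $K^{-1/2}$ by $K^{1/2}$ is one.
So flatness of the normal bundle already fails to be sufficient for curves in threefolds.

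\section{Concluding remarks}

\subsection{About the hypotheses on $Y$}

Let $Y$ be compact, reduced and simply connected, and suppose that a cocycle $(a_{ij})$ has a nonzero class in $H^1(Y,\OO_Y)$.
Gluing by $y_j=y_i/(1+a_{ij}y_i)$ gives a neighborhood with trivial normal bundle.
A formal foliation on it would have trivial holonomy, hence a global equation $y=cy_i+b_iy_i^2+\dots$ with $c\in\CC^*$.
Comparing charts gives $b_j-b_i=ca_{ij}$, which is impossible.

This applies to a Calabi--Eckmann structure on $S^3\times S^3$, and to a rational curve with one cusp.
So theorem \ref{thm_main} fails if either the K\"ahler hypothesis or weak normality is dropped.

\subsection{About convergence}

Our results are formal, and their analytic versions are false in general.
Mishustin \cite{mishustin} constructed an elliptic curve in a surface, with trivial normal bundle, which is a leaf of no holomorphic foliation.

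When $\theta=0$, the canonical foliation is the one with unitary linear holonomy considered by Ueda.
It converges under the arithmetic conditions of \cite{ueda,koike_codim,gs}.
It also converges for a smooth hypersurface of a compact K\"ahler manifold, by a theorem of Koike and Takakura \cite[Corollary 1.2]{kt}; elliptic curves in compact surfaces had been treated in \cite{cfstz}.
We do not address its convergence when $\theta\neq0$.

\subsection{About other normalizations}

The proof of existence and uniqueness in section \ref{sec_foliation} works for any class of local systems which satisfies (a), (b) and (d) and contains a flat structure on $N^*$.

For instance, let $C$ be a curve of genus $g$, let $\alpha_i,\beta_i$ be standard generators of $\pi_1(C)$, and let $F_g$ be the free group obtained by killing the $\alpha_i$.
Consider the unipotent representations $\mb{W}$ of $F_g$, as in \cite{fl}.
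The maps $H^q(F_g,\mb{W})\to H^q(C,W)$ are bijective for $q=0,1$.
For $\mb{W}=\CC$, this holds because a holomorphic $1$-form is determined by its periods along the $\alpha_i$.
The general case follows from the five lemma, since $H^2$ vanishes on both sides.
So this class satisfies (a), (b) and (d).

Consequently, a curve with trivial normal bundle, in any codimension, is a leaf of a unique formal foliation whose holonomy is tangent to the identity and trivial along the $\alpha_i$.
In codimension one this is \cite[Theorem 1]{thom}.
That foliation depends on the choice of the loops, whereas the one of theorem \ref{thm_main} is preserved by all automorphisms of the neighborhood and is compatible with finite \'etale coverings.

\end{document}
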